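\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\inner}[2]{\langle{#1},{#2}\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{Outer bi-Lipschitz extensions of near-isometric maps
between Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We prove that a map of distortion $1+\varepsilon$ from an arbitrary
  subset of $\R^n$ into $\R^m$ has an outer extension to $\R^n$ of
  distortion $1+O(1/\log^2(1/\varepsilon))$, uniformly in $n$ and $m$.
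  This order is optimal, and it solves a problem of Mahabadi,
  Makarychev, Makarychev and Razenshteyn. The map also extends to a
  homeomorphism of $\R^{n+m}$ of distortion
  $1+O(1/\log(1/\varepsilon))$, which is the optimal order for
  homeomorphisms. Both results hold in Hilbert spaces.
  \\
  \\
  2020 Mathematics Subject Classification: 46B85, 54C20, 47H05, 30L05.
  \\
  \\
  Key words: Bi-Lipschitz extension, Kirszbraun theorem, convex duality,
  monotone operator, Pick function.
\end{abstract}

\section{Introduction}

Let $H$ and $K$ be real Hilbert spaces and let $A\subset H$ have at least
two points. The \emph{distortion} of an injective map $f:A\to K$ is the
product of the Lipschitz constants of $f$ and $f^{-1}$. Thus $f$ has
distortion at most $D$ exactly when, after multiplication by a positive
constant,
\begin{equation}\label{eq:dist}
  D^{-1}\norm{x-y}^2\leq\norm{f(x)-f(y)}^2\leq D\norm{x-y}^2,
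  \qquad\forall x,y\in A.
\end{equation}
An \emph{outer extension} of $f$ is a map $F:H\to K\oplus E$, where $E$ is
another Hilbert space, such that $F(x)=(f(x),0)$ for all $x\in A$.

By Kirszbraun's theorem~\cite{Kir}, the upper bound in \eqref{eq:dist} can
be kept on all of $H$ with $E=\{0\}$. To keep a lower bound one needs
additional coordinates, as is shown by any non-monotone map of three
points of $\R$ into $\R$. Alestalo and V\"ais\"al\"a~\cite{AV} observed
that additional coordinates are enough. Mahabadi, Makarychev, Makarychev
and Razenshteyn, who applied outer extensions to dimension reduction,
obtained a linear bound:

\begin{theorem}[\cite{MMMR}]\label{th:3D}
  If $A\subset\R^n$ and $f:A\to\R^m$ has distortion at most $D$, then $f$
  has an outer extension $F:\R^n\to\R^{m+n}$ of distortion at most $3D$.
\end{theorem}

This bound does not improve when $f$ is almost an isometry. Let
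$D^*(\varepsilon)$ be the infimum of the numbers $D'$ such that, for all
$n$, $m$ and $A\subset\R^n$, every $f:A\to\R^m$ of distortion at most
$1+\varepsilon$ has an outer extension $F:\R^n\to\R^{m'}$, for some finite
$m'$, of distortion at most $D'$. The problem posed in~\cite{MMMR} is to
find the behavior of $D^*(\varepsilon)$ as $\varepsilon\to0$, and first of
all to decide whether $D^*(\varepsilon)\to1$. The following partial results
were proved there.

\begin{theorem}[\cite{MMMR}]\label{th:partial}
  As $\varepsilon\to0$:
  \begin{enumerate}
  \item $D^*(\varepsilon)\geq1+c/\log^2(1/\varepsilon)$ for some $c>0$.
  \item If $n=m=1$, there is an outer extension of distortion
    $1+O(1/\log^2(1/\varepsilon))$.
  \item For all $n$ and $m$, there is an outer extension to any single
    additional point with distortion $1+O(\sqrt\varepsilon)$.
  \end{enumerate}
\end{theorem}

An older line of work concerns the extension of near-isometric maps to
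near-isometric \emph{homeomorphisms} of $\R^n$; see Tukia and
V\"ais\"al\"a~\cite{TV} and Alestalo, Trotsenko and
V\"ais\"al\"a~\cite{ATV}. No coordinates are added in those results, but
they need geometric assumptions on $A$ and their constants depend on the
dimension. To our knowledge, no bound tending to $1$ was known for
arbitrary sets, uniformly in the dimension.

Our aim is to solve the problem of~\cite{MMMR}. We prove that
\[
  D^*(\varepsilon)=1+\Theta\left(\frac1{\log^2(1/\varepsilon)}\right)
\]
(Corollary~\ref{cr:main}). We also show that $(x,0)\mapsto(0,f(x))$ extends
to a homeomorphism of $H\oplus K$ of distortion
$1+O(1/\log(1/\varepsilon))$, and that this order is optimal. In
particular, the $m+n$ coordinates of Theorem~\ref{th:3D} suffice for a
distortion tending to $1$. For general $D$, and with more coordinates, we
replace $3D$ by $2D$.

The proofs use convex duality, in the spirit of Ball~\cite{Ball} and of
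Linial, London and Rabinovich~\cite{LLR}. An obstruction to the extension
is a finite electrical network whose conductances have both signs. When all
the conductances are positive, the boundary data $x$ and $f(x)$ have almost
the same energy. We carry this information to signed conductances by
analytic continuation. The analytic dependence of the energy on the ratio
of two conductivities is a classical tool in the theory of composite
materials, due to Bergman~\cite{Ber} and to Golden and
Papanicolaou~\cite{GP}. The homeomorphism is obtained from a vector field
through Minty's correspondence between monotone and nonexpansive
maps~\cite{Minty}.

Section~\ref{sec:basic} fixes the notation and collects classical facts.
Section~\ref{sec:prel} contains the estimates for networks and a reduction
to finite dimensional targets. The extension theorem and the matching lower
bounds are proved in Section~\ref{sec:main}.

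\section{Basic Results and Notation}\label{sec:basic}

Direct sums are orthogonal, and $K$ is identified with $K\oplus\{0\}$. When
a pair of points $x,y$ is understood, we write $\Delta u=u(x)-u(y)$ and
$\Delta x=x-y$. For $D>1$ we put
\begin{equation}\label{eq:ell}
  \ell=\ell(D)=\log\frac{\sqrt D+1}{\sqrt D-1}.
\end{equation}
Note that $\ell(1+\varepsilon)\geq\log(4/\varepsilon)$.

We shall average maps without changing their common values in $K$. Let
$\theta=(\theta_i)$ be a finite probability vector and let $v=(v_i)$, with
$v_i\in K\oplus E_i$. Denote by $\bar v$ the $K$-component of
$\sum\theta_iv_i$ and define
\[
  \M_\theta(v)=\Big(\bar v,\;\big(\sqrt{\theta_i}\,(v_i-\bar v)\big)_i\Big)
  \in K\oplus\bigoplus_i(K\oplus E_i).
\]
The map $\M_\theta$ is linear, and
\begin{equation}\label{eq:mix}
  \norm{\M_\theta(v)}^2=\sum_i\theta_i\norm{v_i}^2,\qquad
  \M_\theta(v)=b\quad\mbox{if } v_i=b\in K\mbox{ for all }i.
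\end{equation}
Moreover, if $\norm{v_i-b}\leq r$ for some $b\in K$ and all $i$, then
\begin{equation}\label{eq:mix2}
  \norm{\M_\theta(v)-\M_{\theta'}(v)}\leq6r\sigma,\qquad
  \sigma=\Big(\sum_i\big(\sqrt{\theta_i}-\sqrt{\theta_i'}\big)^2\Big)^{1/2}.
\end{equation}
Indeed, we may take $b=0$. Then $\bar v$ changes by at most
$r\sum|\theta_i-\theta_i'|\leq2r\sigma$, and the remaining part of
$\M_\theta(v)$ changes by at most $2r\sigma+2r\sigma$.

Let $Y$ be a finite set and let $B\subset Y$ have at least two points. A
\emph{weight} $w$ assigns a real number $w_{xy}$ to each unordered pair of
distinct points of $Y$. It is \emph{positive} if all $w_{xy}>0$. For maps
$u,v$ from $Y$ to a Hilbert space, define
\[
  \E_w(u,v)=\sum_{\{x,y\}}w_{xy}\inner{\Delta u}{\Delta v},
  \qquad \E_w(u)=\E_w(u,u).
\]
These forms are extended \emph{bilinearly} to complexifications. A
\emph{Pick function} will mean a rational function with real coefficients
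which maps the open upper half-plane into itself. Such a function is
strictly increasing on every real interval without poles.

Let $P=\E_w$ and $Q=\E_{w'}$, with $w'$ positive. Then $Q$ is positive
definite on the real functions vanishing on $B$, so $P+\zeta Q$ is
nondegenerate on these functions for all $\zeta\in\C$ outside a finite
subset of $\R$. For such $\zeta$, every map $u$ from $B$ to a real Hilbert
space has a unique complex extension $u_\zeta$ to $Y$ satisfying
\begin{equation}\label{eq:harm}
  (P+\zeta Q)(u_\zeta,\varphi)=0\quad
  \mbox{for all $\varphi$ vanishing on $B$}.
\end{equation}
We call $s_u(\zeta)=(P+\zeta Q)(u_\zeta,u_\zeta)$ the \emph{energy
function} of $u$. Its basic properties are well known;
see~\cite{GP,DB}.

\begin{lemma}\label{lm:energy}
  Let $u$ be nonconstant on $B$.
  \begin{enumerate}
  \item $s_u(\zeta)=P(u_\zeta,\overline{u_\zeta})
    +\zeta Q(u_\zeta,\overline{u_\zeta})$, and $s_u$ is a Pick function.
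  \item If $\zeta\in\R$ and $P+\zeta Q$ is positive definite on the
    functions vanishing on $B$, then $s_u(\zeta)$ is the minimum of
    $P+\zeta Q$ over the real extensions of $u$ to $Y$.
  \item Suppose that $v$ is another map on $B$, with
    \begin{equation}\label{eq:uv}
      D^{-1}\norm{\Delta u}^2\leq\norm{\Delta v}^2\leq D\norm{\Delta u}^2
      \quad\mbox{for all pairs in $B$}.
    \end{equation}
    If $\zeta\in\R$ and the weight $w+\zeta w'$ is positive, then
    $s_u(\zeta),s_v(\zeta)>0$ and
    $D^{-1}\leq s_v(\zeta)/s_u(\zeta)\leq D$. If $-(w+\zeta w')$ is
    positive, then $s_u(\zeta),s_v(\zeta)<0$ and the same bounds hold.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The function $s_u$ is real rational by Cramer's rule. Since
  $\overline{u_\zeta}-u_\zeta$ vanishes on $B$, the formula in item 1
  follows from \eqref{eq:harm}. It gives
  $\im s_u(\zeta)=Q(u_\zeta,\overline{u_\zeta})\im\zeta$, and the first
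  factor is positive. Item 2 also follows from \eqref{eq:harm}.

  For item 3, minimize over the values at the points of $Y\setminus B$,
  one point at a time, using the star-mesh identity
  \[
    \min_\xi\sum_ic_i\norm{\xi-\xi_i}^2
    =\sum_{i<j}\frac{c_ic_j}{\sum_kc_k}\norm{\xi_i-\xi_j}^2,\qquad c_i>0.
  \]
  We get $s_u(\zeta)=\sum_{\{x,y\}\subset B}c_{xy}\norm{\Delta u}^2$ with
  positive coefficients which do not depend on $u$. This proves the first
  assertion. The second follows by changing the sign of the weight, which
  does not affect \eqref{eq:harm}.
\end{proof}

Four further classical results will be needed.

\begin{theorem}\label{th:tools}
  \hfill
  \begin{enumerate}
  \item {\rm (Two-constants theorem, see \cite{Ran})} Let $R$ be
    holomorphic with $|R|\leq1$ in the upper half-plane. If
    $\limsup|R|\leq e^{-\ell}$ at every point of $\R\setminus[-1,1]$, then
    $|R(i\kappa)|\leq\exp(-\frac{2\ell}\pi\arctan\kappa)$ for all
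    $\kappa>0$.
  \item {\rm (\cite{FGH})} If finitely many real convex functions on a
    convex set are never simultaneously negative, then some nontrivial
    combination of them with nonnegative coefficients is nonnegative
    everywhere.
  \item {\rm (\cite{Minty})} If $U$ is a continuous map of a Hilbert space
    into itself and $\inner{\Delta U}{\Delta x}\geq c\norm{\Delta x}^2$ for
    some $c>0$ and all pairs, then $U$ is bijective.
  \item {\rm (\cite{Nash})} Let $k\geq n+2$. A smooth immersion of an open
    cube of $\R^n$ into $\R^k$ with Lipschitz constant less than $1$ is a
    limit, uniformly on compact sets, of $C^1$ maps whose derivative is a
    linear isometry at every point.
  \end{enumerate}
\end{theorem}

\section{Preliminary Results}\label{sec:prel}

We begin with two comparison lemmas for Pick functions. Throughout, $D>1$,
$\ell$ is given by \eqref{eq:ell}, and square roots are principal. If $a$
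and $b$ are Pick functions and $\zeta\notin\R$, then $\sqrt{a(\zeta)}$ and
$\sqrt{b(\zeta)}$ lie in the same open quadrant. Hence
\begin{equation}\label{eq:R}
  R=\frac{\sqrt b-\sqrt a}{\sqrt b+\sqrt a}
\end{equation}
is holomorphic and satisfies $|R|<1$ off the real axis. At a real point
where $a$ and $b$ are finite and nonzero and $D^{-1}\leq b/a\leq D$, the
limit of $|R|$ is at most $e^{-\ell}$.

\begin{lemma}\label{lm:zero}
  Let $a,b$ be Pick functions without poles in $[-1,\infty)$. Suppose that
  on $[0,\infty)$ they are positive and $D^{-1}\leq b/a\leq D$. If
  $b(-1)=0$, then
  \[
    a(-t_0)\geq0,\qquad\mbox{where}\quad
    t_0=\frac1{\cosh^2(\pi^2/(2\ell))}.
  \]
\end{lemma}

\begin{proof}
  Suppose that $a(-t_0)<0$. Then $a(-\tau)=0$ for some $0<\tau<t_0$. By
  monotonicity, $a$ and $b$ are positive on $(-\tau,\infty)$, and
  \begin{equation}\label{eq:signs}
    a<0<b\quad\mbox{on }(-1,-\tau).
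  \end{equation}
  So the function $R$ of \eqref{eq:R} is holomorphic on
  $\C\setminus(-\infty,-\tau]$, with $|R|<1$ there and $|R|\leq e^{-\ell}$
  on $[0,\infty)$. Define
  \[
    r(s+i\vartheta)=R\big(\tau\sinh^2(s+i\vartheta)\big),
    \qquad s\in\R,\quad0\leq\vartheta<\pi/2.
  \]
  This makes sense because
  $\sinh(s+i\vartheta)=\sinh s\cos\vartheta+i\cosh s\sin\vartheta$ is
  purely imaginary only for $s=0$, when its modulus is less than $1$. The
  three lines theorem, applied on strips of width tending to $\pi/2$, gives
  \begin{equation}\label{eq:three}
    \log|r(s+i\vartheta)|\leq-\frac{2\ell}\pi\Big(\frac\pi2-\vartheta\Big).
  \end{equation}

  Define $s_1>0$ by $\tau\cosh^2s_1=1$, and let $0<s<s_1$. As
  $\vartheta\uparrow\pi/2$, the point $\tau\sinh^2(s+i\vartheta)$ tends to
  $-\tau\cosh^2s\in(-1,-\tau)$ from the upper half-plane, where
  $\sqrt a=i\sqrt{-a}$. By \eqref{eq:signs}, $r$ therefore continues
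  holomorphically across the segment $\{s+i\pi/2:0<s<s_1\}$. On this
  segment
  \[
    r=-e^{i\phi(s)},\qquad \phi(s)=2\arctan\sqrt{-b/a}\in(0,\pi),
  \]
  with $a$ and $b$ evaluated at $-\tau\cosh^2s$. Both sides of
  \eqref{eq:three} vanish on the segment, so
  $\partial_\vartheta\log|r|\geq2\ell/\pi$ there. The Cauchy-Riemann
  equations give $\phi'\leq-2\ell/\pi$. Since $\phi$ takes values in
  $(0,\pi)$, we conclude that $s_1\leq\pi^2/(2\ell)$. This means that
  $\tau\geq t_0$, a contradiction.
\end{proof}

\begin{lemma}\label{lm:imag}
  Let $\ell>2$ and $\kappa=\tan(\pi/\ell)$. Let $a,b$ be Pick functions
  which, for real $|\zeta|>1$, are finite, have the sign of $\zeta$ and
  satisfy $D^{-1}\leq b/a\leq D$. Then
  \[
    |b(i\kappa)-a(i\kappa)|\leq\im a(i\kappa)+\kappa\,|\re a(i\kappa)|.
  \]
\end{lemma}

\begin{proof}
  Let $\mu=\re a(i\kappa)$ and add $|\mu|\zeta-\mu$ to both $a$ and $b$.
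  The resulting functions $a_1,b_1$ satisfy the same assumptions, and
  $|a_1(i\kappa)|=\im a(i\kappa)+\kappa|\mu|$. Form $R$ from $a_1,b_1$ as
  in \eqref{eq:R}. By item 1 of Theorem~\ref{th:tools},
  $|R(i\kappa)|\leq e^{-2}$. Hence, at $i\kappa$,
  \[
    \frac{|b-a|}{|a_1|}=\left|\frac{b_1}{a_1}-1\right|
    =\frac{4|R|}{|1-R|^2}\leq\frac{4e^{-2}}{(1-e^{-2})^2}<1.\qedhere
  \]
\end{proof}

The next two propositions are the dual forms of our extension results. In
both of them $Y$ is a finite subset of a Hilbert space, $\iota$ is the
inclusion map of $Y$, and $B\subset Y$ has at least two points. With $t_0$
as in Lemma~\ref{lm:zero}, consider the two choices
\begin{align}
  \alpha&=Dt_0, &\beta&=D(2-t_0), &
  \beta/\alpha&=\cosh(\pi^2/\ell),\label{eq:ab1}\\
  \alpha&=(2D+1/\beta)^{-1}, &\beta&=2D-1/D, &
  \beta/\alpha&=4D^2-1.\label{eq:ab2}
\end{align}

\begin{proposition}\label{pr:dual1}
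  Let $Y\subset H$ and let $f:B\to K$ satisfy \eqref{eq:dist} on $B$. Let
  $P=\E_{w_1}$ and $Q=\E_{w_2}$, with $w_1,w_2$ positive, and suppose that
  $P-Q$ is positive definite on the functions vanishing on $B$. If
  $(\alpha,\beta)$ is given by \eqref{eq:ab1} or by \eqref{eq:ab2}, then
  $f$ has an extension $F:Y\to K$ such that
  \[
    P(F)-Q(F)\leq\beta P(\iota)-\alpha Q(\iota).
  \]
\end{proposition}

\begin{proof}
  Let $a$ and $b$ be the energy functions of $\iota|_B$ and $f$. Put
  $p=P(\iota)$, $q=Q(\iota)$ and $\mu=b(-1)$. Item 2 of
  Lemma~\ref{lm:energy} applies for $\zeta\geq-1$ and item 3 for
  $\zeta\geq0$. Thus $a$ and $b$ are finite, increasing and concave on
  $[-1,\infty)$,
  \begin{equation}\label{eq:tangent}
    a(\zeta)\leq p+\zeta q,\qquad\forall\zeta\geq-1,
  \end{equation}
  and what we have to prove is $\mu\leq\beta p-\alpha q$.

  For the choice \eqref{eq:ab1}, inequality \eqref{eq:tangent} gives
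  \begin{equation}\label{eq:split}
    \beta p-\alpha q=D(p-t_0q)+D(1-t_0)p\geq Da(-t_0)+(1-t_0)Da(0).
  \end{equation}
  If $\mu\leq0$, the functions $a-\mu/D$ and $b-\mu$ satisfy the
  assumptions of Lemma~\ref{lm:zero}. So $Da(-t_0)\geq\mu$, and
  \eqref{eq:split} gives the claim. If $\mu>0$, apply Lemma~\ref{lm:zero}
  to $a+\mu\zeta/D$ and $b+\mu\zeta$ to get $Da(-t_0)\geq t_0\mu$. As
  $Da(0)\geq b(0)\geq\mu$, the claim again follows from \eqref{eq:split}.

  For the choice \eqref{eq:ab2}, concavity of $b$ gives
  \begin{equation}\label{eq:conc}
    \mu\leq2b(0)-b(1)\leq2Da(0)-\frac{a(1)}D=\beta a(0)-\frac{a(1)-a(0)}D.
  \end{equation}
  Let $u_0$ and $u_1$ be the extensions of $\iota|_B$ which minimize $P$
  and $P+Q$. By \eqref{eq:harm},
  \[
    P(\iota-u_0)=p-a(0),\qquad P(u_1-u_0)+Q(u_1)=a(1)-a(0).
  \]
  Write $\iota=u_1+(u_0-u_1)+(\iota-u_0)$. The last two terms vanish on
  $B$, so $Q\leq P$ on them, and
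  \[
    \sqrt q\leq\sqrt{2(a(1)-a(0))}+\sqrt{p-a(0)}.
  \]
  By the Cauchy-Schwarz inequality,
  \[
    \alpha q=\frac q{2D+1/\beta}\leq\frac{a(1)-a(0)}D+\beta\,(p-a(0)).
  \]
  Adding this to \eqref{eq:conc} completes the proof.
\end{proof}

Let $J$ be the reflection of $H\oplus K$ given by $J(h,k)=(-h,k)$.

\begin{proposition}\label{pr:dual2}
  Let $\ell>2$ and $\kappa=\tan(\pi/\ell)$. Let $Y\subset H\oplus K$ and
  suppose that the two components $u,v$ of $\iota|_B$ satisfy
  \eqref{eq:uv}. Let $P=\E_{w_1-w_2}$ and $Q=\E_{w_1+w_2}$, with $w_1,w_2$
  positive. Then there exists $V:Y\to H\oplus K$ such that $V=J$ on $B$ and
  \[
    P(V,\iota)+\frac\kappa{25}\,Q(V)\leq\frac72\,\kappa\,Q(\iota).
  \]
\end{proposition}

\begin{proof}
  In this proof, norms of maps refer to the Hilbert space of maps
  $Y\to H\oplus K$ modulo constants, with inner product $Q$, or to its
  complexification. Scale the weights so that $\norm\iota=1$. Write
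  $P(\cdot,\cdot)=Q(T\cdot,\cdot)$, where $T$ is self-adjoint and
  $\norm T\leq1$. Let $\Pi$ be the orthogonal projection onto the maps
  vanishing on $B$, let $T_0$ be the restriction of $\Pi T$ to these maps,
  and put
  \[
    g=\Pi T\iota,\qquad\rho=\norm g/\kappa.
  \]
  Let $\tilde\iota=(\tilde u,\tilde v)$ be the extension of $\iota|_B$
  given by \eqref{eq:harm} for $\zeta=i\kappa$. Explicitly,
  \[
    \tilde\iota=(\iota-\Pi\iota)+(T_0+i\kappa)^{-1}T_0\Pi\iota
    -(T_0+i\kappa)^{-1}g.
  \]
  The first two terms are orthogonal, and the second has norm at most
  $\norm{\Pi\iota}$. Hence $\norm{\tilde\iota}\leq1+\rho$.

  The weight of $P+\zeta Q$ is $(\zeta+1)w_1+(\zeta-1)w_2$. So, by
  Lemma~\ref{lm:energy}, the functions $a=s_u$ and $b=s_v$ satisfy the
  assumptions of Lemma~\ref{lm:imag}, and
  \[
    \im a(i\kappa)=\kappa\norm{\tilde u}^2,\qquad
    |\re a(i\kappa)|\leq\norm{\tilde u}^2.
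  \]
  Therefore $|b(i\kappa)-a(i\kappa)|\leq2\kappa\norm{\tilde u}^2$. The same
  bound holds with $\tilde v$, by symmetry. Averaging the two bounds,
  \[
    |b(i\kappa)-a(i\kappa)|\leq\kappa\norm{\tilde\iota}^2.
  \]
  The map $J\tilde\iota$ satisfies \eqref{eq:harm} and
  $\iota-\tilde\iota$ vanishes on $B$, so
  \[
    (P+i\kappa Q)(J\tilde\iota,\iota)
    =(P+i\kappa Q)(J\tilde\iota,\tilde\iota)=b(i\kappa)-a(i\kappa).
  \]
  Taking real parts, we get
  $P(\re J\tilde\iota,\iota)\leq\kappa\norm{\tilde\iota}^2
  +\kappa\norm{\tilde\iota}$.

  Now define $V=\re J\tilde\iota-4g/\kappa$. Then $V=J$ on $B$ and
  $\norm V\leq1+5\rho$. Since $P(g,\iota)=\norm g^2$,
  \begin{align*}
    \frac{P(V,\iota)}\kappa+\frac{Q(V)}{25}
    &\leq(1+\rho)^2+(1+\rho)-4\rho^2+\frac{(1+5\rho)^2}{25}\\
    &=\frac{51}{25}+\frac{17}5\rho-2\rho^2
    \leq\frac{51}{25}+\frac{289}{200}<\frac72.\qedhere
  \end{align*}
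\end{proof}

The rest of this section serves only to make the target finite dimensional
when $H=\R^n$ and $K=\R^m$. We treat a cube first.

\begin{lemma}\label{lm:cube}
  Let $C=[-2,2]^n$, $0<c\leq1$ and $0<\eta,\gamma<1$. There exists
  $k=k(n,c,\eta,\gamma)$ with the following property. Let $F$ map $\R^n$
  into a Hilbert space $G$, with
  $c\norm{\Delta x}\leq\norm{\Delta F}\leq\norm{\Delta x}$. Then there is a
  map $F'$ from $C$ into a Hilbert space containing $G$, whose range spans
  at most $k$ dimensions, such that on $C$
  \[
    \norm{F'-F}\leq\gamma,\qquad
    (1-\eta)c\norm{\Delta x}\leq\norm{\Delta F'}\leq\norm{\Delta x}.
  \]
\end{lemma}

\begin{proof}
  We may assume that $G$ is infinite dimensional and, at the cost of one
  dimension, that $F(0)=0$. We first allow $k$ to depend on $F$.

  Project $F$ onto the span of its values on a fine net of $[-3,3]^n$, and
  mollify. This gives smooth $1$-Lipschitz maps $g$ with finite dimensional
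  range, arbitrarily close to $F$ on $C$. For small $t>0$, apply item 4 of
  Theorem~\ref{th:tools} to $x\mapsto((1-t)g(x),tx,0,0)$. We see that $F$
  is a uniform limit on $C$ of $C^1$ maps with finite dimensional range and
  isometric derivative. All these maps are $1$-Lipschitz on $C$.

  Fix an integer $L\geq2/\eta$ and let $\rho_0=1$. For $j=1,\dots,L$,
  choose such a map $g_j$ within $\min\{\gamma,\eta c\rho_{j-1}/4\}$ of
  $F$. The inequality
  \[
    \norm{\Delta g_j}\geq(1-\eta/2)c\norm{\Delta x}
  \]
  holds on $C$ when $\norm{\Delta x}\geq\rho_{j-1}$. By uniform continuity
  of the derivative, there is $0<\rho_j<\rho_{j-1}$ such that it also holds
  when $\norm{\Delta x}<\rho_j$. So for each pair it fails for at most one
  $j$. By \eqref{eq:mix}, with $G$ in the role of $K$ and $\theta_j=1/L$,
  the map $F'=\M_\theta(g_1,\dots,g_L)$ satisfies the required
  inequalities.

  To make $k$ uniform, fix a $\gamma$-net of $C$, with $N$ points. For each
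  $F$ choose an $N$-dimensional subspace of its target which contains the
  values on the net. Identify it with $\R^N$ and let $\hat F$ be the
  projection of $F|_C$ onto it, so that $\norm{\hat F-F}\leq\gamma$. By the
  Arzel\`a-Ascoli theorem, there are finitely many admissible maps $F_l$
  such that every $\hat F$ is within $\gamma$ of some $\hat F_l$. The
  corresponding $F_l'$ takes values in $\R^N\oplus E_l$, with $E_l$ finite
  dimensional. Regarded as a map into $G\oplus E_l$, it is within $4\gamma$
  of $F$. It remains to replace $\gamma$ by $\gamma/4$.
\end{proof}

We now glue these maps, reusing coordinates periodically as in Assouad's
embedding theorem~\cite{Ass}.

\begin{proposition}\label{pr:finite}
  Let $A\subset\R^n$ be nonempty, $K=\R^m$, and let $F:\R^n\to K\oplus E$
  have distortion less than $D'$, with $F(A)\subset K$. Then there is
  $F':\R^n\to K\oplus E'$ of distortion less than $D'$, with $E'$ finite
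  dimensional and $F'=F$ on $A$.
\end{proposition}

\begin{proof}
  We may assume that $A$ is closed and that
  $c\norm{\Delta x}\leq\norm{\Delta F}\leq\norm{\Delta x}$, with $1/c<D'$.
  Let $d(x)$ be the distance from $x$ to $A$. Fix $0<\eta<1$ and then $M$
  such that
  \[
    M\geq\frac4{\eta^2},\qquad
    \frac\pi2\left(\frac1{\log M}+\frac{\sqrt n}M\right)\leq\eta.
  \]
  Let $\chi(t)=\cos(\pi t/2)$ for $|t|\leq1$ and $\chi(t)=0$ otherwise. The
  curve $t\mapsto(\chi(t-j))_{j\in\Z}$ lies in the unit sphere of
  $\ell_2(\Z)$ and has speed $\pi/2$. For $i=(j,\nu)\in\Z\times\Z^n$ and
  $x\notin A$, put $R_j=M^{j+2}$ and
  \[
    \psi_i(x)=\chi(\log_Md(x)-j)\prod_{l=1}^n\chi(x_l/R_j-\nu_l),
    \qquad\theta_i(x)=\psi_i(x)^2.
  \]
  Then $\sum_i\theta_i(x)=1$. Call $i$ \emph{active} at $x$ if
  $\theta_i(x)>0$. In that case $M^{j-1}<d(x)<M^{j+1}$. If
  $0<d(y)\leq d(x)$, we change the factors of $\psi_i$ one at a time,
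  starting with the first, and obtain
  \begin{equation}\label{eq:slow}
    \norm{\psi(x)-\psi(y)}_{\ell_2}
    \leq\frac\pi2\left(\frac1{\log M}+\frac{\sqrt n}M\right)
    \frac{\norm{\Delta x}}{d(y)}\leq\eta\,\frac{\norm{\Delta x}}{d(y)}.
  \end{equation}

  Apply Lemma~\ref{lm:cube}, rescaled, on the cube $C_i=R_j(\nu+C)$, with
  $\gamma=M^{-4}$. After identifying the span of the components orthogonal
  to $K$ with a subspace of $\R^k$, we have maps $F_i:C_i\to K\oplus\R^k$
  such that
  \begin{gather}
    (1-\eta)c\norm{\Delta x}\leq\norm{\Delta F_i}\leq\norm{\Delta x},
    \label{eq:Fi1}\\
    \big|\,\norm{F_i(x)-b}-\norm{F(x)-b}\,\big|\leq M^{j-2},
    \qquad\forall x\in C_i,\ b\in K.\label{eq:Fi2}
  \end{gather}
  The \emph{color} of $i$ is its class modulo $3$ in each coordinate.
  Reserve one copy of $K\oplus\R^k$ for each of the $3^{n+1}$ colors. The
  indices active at one point have different colors, so we may define
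  $F'=F$ on $A$ and
  \[
    F'(x)=\M_{\theta(x)}\big((F_i(x))_i\big),\qquad x\notin A,
  \]
  where the block of index $i$ is placed in the copy reserved for its
  color. By \eqref{eq:mix} and \eqref{eq:Fi2},
  \begin{equation}\label{eq:toK}
    \big|\,\norm{F'(x)-b}-\norm{F(x)-b}\,\big|\leq\eta\,d(x),
    \qquad\forall x\in\R^n,\ b\in K.
  \end{equation}

  Take $x\neq y$ with $d(y)\leq d(x)$, and let $b$ be the value of $F$ at a
  point of $A$ nearest to $y$. Then $\norm{F(y)-b}\leq d(y)$ and
  $\norm{F'(y)-b}\leq2d(y)$. If $d(y)\leq\eta\norm{\Delta x}$, then
  \eqref{eq:toK} gives
  \[
    \big|\,\norm{\Delta F'}-\norm{\Delta F}\,\big|
    \leq3d(y)+\eta\,d(x)\leq5\eta\norm{\Delta x}.
  \]

  Otherwise $\norm{\Delta x}<d(y)/\eta$, and so
  $d(x)\leq2d(y)/\eta\leq\sqrt M\,d(y)$. Consider the indices $i=(j,\nu)$
  active at $x$ or at $y$. For each of them $\norm{\Delta x}<R_j$ and
  $M^{j-2}\leq d(y)$. Hence $x,y\in C_i$ and $\norm{F_i(y)-b}\leq2d(y)$.
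  Their first entries differ by at most $2$, and when these entries agree
  the others differ by at most $2$. So their colors are different. Let
  $\xi=\M_{\theta(x)}((F_i(y))_i)$. By \eqref{eq:mix2} and \eqref{eq:slow},
  $\norm{F'(y)-\xi}\leq12\eta\norm{\Delta x}$. By \eqref{eq:mix} and
  \eqref{eq:Fi1},
  \[
    (1-\eta)c\norm{\Delta x}\leq\norm{F'(x)-\xi}\leq\norm{\Delta x}.
  \]

  In both cases $\norm{\Delta F'}/\norm{\Delta x}$ lies between
  $(1-\eta)c-12\eta$ and $1+12\eta$. A small enough $\eta$ gives the
  result.
\end{proof}

\section{Main Results}\label{sec:main}

We can now prove the extension theorem.

\begin{theorem}\label{th:main}
  Let $H,K$ be real Hilbert spaces and $A\subset H$. Suppose that
  $f:A\to K$ satisfies \eqref{eq:dist} with $D>1$, and let
  \[
    \ell=\log\frac{\sqrt D+1}{\sqrt D-1},\qquad
    D_0=\min\left\{\sqrt{\cosh(\pi^2/\ell)},\ \sqrt{4D^2-1}\right\}.
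  \]
  Then
  \begin{enumerate}
  \item $f$ has an outer extension $F:H\to K\oplus E$ of distortion at most
    $D_0$.
  \item If $H$ and $K$ are finite dimensional and $D'>D_0$, then $f$ has an
    outer extension of distortion less than $D'$ with $E$ finite
    dimensional.
  \item If $\ell\geq13$, there is a bijection $\Phi$ of $H\oplus K$ such
    that
    \[
      \Phi(x,0)=(0,f(x)),\qquad\forall x\in A,
    \]
    and both $\Phi$ and $\Phi^{-1}$ are Lipschitz with constant
    \[
      \frac{1+4\tan(\pi/\ell)}{1-4\tan(\pi/\ell)}.
    \]
  \end{enumerate}
\end{theorem}

\begin{proof}
  For item 1, take $(\alpha,\beta)$ from \eqref{eq:ab1} or \eqref{eq:ab2},
  with $\beta/\alpha=D_0^2$. Let $Y\subset H$ be finite, with at least two
  points in $B=Y\cap A$. Let $\mathcal C$ be the set of all vectors
  $(\norm{\Delta F}^2)_{\{x,y\}\subset Y}$, where $F$ maps $Y$ into some
  space $K\oplus E$ and $F=f$ on $B$. By \eqref{eq:mix}, $\mathcal C$ is
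  convex. We claim that its closure meets the compact box
  \[
    \prod_{\{x,y\}\subset Y}
    \big[\alpha\norm{\Delta x}^2,\ \beta\norm{\Delta x}^2\big].
  \]
  If not, strict separation gives a weight $w$, with positive and negative
  parts $w^+$ and $w^-$, such that
  \begin{equation}\label{eq:sep}
    \inf_F\E_w(F)>\beta\,\E_{w^+}(\iota)-\alpha\,\E_{w^-}(\iota).
  \end{equation}
  Any multiple of a real function $\varphi$ vanishing on $B$ can be
  appended to $F$ as a new coordinate. Hence $\E_w(\varphi)\geq0$ for all
  such $\varphi$. For $t>0$, put $w_1=w^++2t$ and $w_2=w^-+t$. These
  weights are positive, and $\E_{w_1}-\E_{w_2}=\E_{w+t}$ is positive
  definite on the functions vanishing on $B$. By
  Proposition~\ref{pr:dual1},
  \[
    \inf_F\E_w(F)\leq\inf_F\E_{w+t}(F)
    \leq\beta\,\E_{w_1}(\iota)-\alpha\,\E_{w_2}(\iota).
  \]
  Letting $t\to0$ contradicts \eqref{eq:sep}, and the claim is proved.

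  Thus, for every such $Y$ and every $t>0$, there is
  $F_{Y,t}:Y\to K\oplus E_{Y,t}$ which equals $f$ on $Y\cap A$ and
  satisfies
  \[
    \alpha\norm{\Delta x}^2-t\leq\norm{\Delta F_{Y,t}}^2
    \leq\beta\norm{\Delta x}^2+t.
  \]
  Take an ultrafilter on the pairs $(Y,t)$ along which $t\to0$ and $Y$
  eventually contains each point of $H$. The ultraproduct of the spaces
  $K\oplus E_{Y,t}$ is a Hilbert space which contains $K$ as the constant
  families. For each $x\in H$, the family $F_{Y,t}(x)$ is eventually
  defined and bounded, and so determines an element $F(x)$ of the
  ultraproduct. Then $F=f$ on $A$ and
  $\alpha\norm{\Delta x}^2\leq\norm{\Delta F}^2\leq\beta\norm{\Delta x}^2$,
  which proves item 1.

  Item 2 follows from item 1 and Proposition~\ref{pr:finite}.

  For item 3, let $\kappa=\tan(\pi/\ell)$, so that $\kappa<1/4$, and put
  \[
    G=H\oplus K,\qquad S=\{\tfrac12(x,f(x)):x\in A\}.
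  \]
  We construct $V:G\to G$ such that $V=J$ on $S$ and
  \begin{equation}\label{eq:V}
    |\inner{\Delta V}{\Delta z}|+\frac\kappa{25}\norm{\Delta V}^2
    \leq4\kappa\norm{\Delta z}^2\quad\mbox{for all pairs in $G$}.
  \end{equation}
  Let $Y\subset G$ be finite, with at least two points in $B=Y\cap S$. On
  the set of maps $V:Y\to G$ with $V=J$ on $B$, consider the convex
  functions
  \[
    \pm\inner{\Delta V}{\Delta z}+\frac\kappa{25}\norm{\Delta V}^2
    -4\kappa\norm{\Delta z}^2,
  \]
  two for each pair in $Y$. Suppose that they are never simultaneously
  negative. By item 2 of Theorem~\ref{th:tools}, there are weights
  $w_1,w_2\geq0$, not both zero, such that
  \[
    \E_{w_1-w_2}(V,\iota)+\frac\kappa{25}\,\E_{w_1+w_2}(V)
    -4\kappa\,\E_{w_1+w_2}(\iota)\geq0
  \]
  for all $V$. If we add $t>0$ to both weights, the left hand side remains
  at least $-8t\kappa\sum\norm{\Delta z}^2$ for all $V$. But by
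  Proposition~\ref{pr:dual2} it is, for some $V$, at most the fixed
  negative number $-\frac\kappa2\E_{w_1+w_2}(\iota)$. For small $t$ this is
  a contradiction. So \eqref{eq:V} can be satisfied on every finite set.

  Fix $z_0\in S$. Condition \eqref{eq:V} makes $V$ a $10$-Lipschitz map, so
  it confines $V(z)$ to the closed ball of center $Jz_0$ and radius
  $10\norm{z-z_0}$. The product of these balls is compact for the weak
  topologies, and each of our conditions defines a closed subset of it.
  This gives $V$ on all of $G$.

  Put $\delta=4\kappa<1$ and $U_\pm=I\pm V$. By \eqref{eq:V},
  \[
    \inner{\Delta U_\pm}{\Delta z}\geq(1-\delta)\norm{\Delta z}^2.
  \]
  So $\norm{\Delta U_\pm}\geq(1-\delta)\norm{\Delta z}$, and $U_+$ and
  $U_-$ are bijective by item 3 of Theorem~\ref{th:tools}. Define
  $\Phi=U_+\circ U_-^{-1}$. For $z=\frac12(x,f(x))\in S$ we have
  $U_-(z)=(x,0)$ and $U_+(z)=(0,f(x))$, so $\Phi(x,0)=(0,f(x))$. Finally,
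  \[
    \norm{\Delta U_\pm}^2
    =\norm{\Delta U_\mp}^2\pm4\inner{\Delta V}{\Delta z}
    \leq\left(1+\frac{4\delta}{(1-\delta)^2}\right)\norm{\Delta U_\mp}^2
    =\left(\frac{1+\delta}{1-\delta}\right)^2\norm{\Delta U_\mp}^2,
  \]
  which gives the Lipschitz constants of $\Phi$ and $\Phi^{-1}$.
\end{proof}

One map on three points shows that both rates have the right order. Item 1
below is the lower bound of~\cite{MMMR}, and item 2 is a form of John's
logarithmic bound on rotation in terms of strain~\cite{John}. We include
short proofs which are valid in every dimension.

\begin{proposition}\label{pr:lower}
  Let $0<\varepsilon\leq1$ and $N=\lceil\log_2(3/\varepsilon)\rceil$.
  Define $f$ on $\{0,2^{-N},1\}\subset\R$ by
  \[
    f(0)=0,\qquad f(2^{-N})=-2^{-N},\qquad f(1)=1.
  \]
  Then $f$ has distortion at most $1+\varepsilon$, and
  \begin{enumerate}
  \item every outer extension of $f$ has distortion at least
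    $\sqrt{1+4/N^2}$;
  \item if $\Phi$ is a bijection between two Hilbert spaces containing
    $\R$, $\Phi$ extends $f$, and both $\Phi$ and $\Phi^{-1}$ are
    $\lambda$-Lipschitz, then $\lambda^4\geq1+2/N$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  The distortion of $f$ is $(1+2^{-N})/(1-2^{-N})\leq1+\varepsilon$.

  Let $F$ be an outer extension of distortion $D'$, multiplied by a
  constant so that
  $|\Delta x|\leq\norm{\Delta F}\leq D'|\Delta x|$. By the parallelogram
  law,
  \begin{align*}
    \norm{F(t)-2F(t/2)}^2
    &=2\norm{F(t/2)}^2+2\norm{F(t)-F(t/2)}^2-\norm{F(t)}^2\\
    &\leq(D'^2-1)t^2.
  \end{align*}
  So the vectors $v_k=2^kF(2^{-k})$ satisfy
  $\norm{v_k-v_{k+1}}\leq\sqrt{D'^2-1}$. The vectors $v_0$ and $v_N$ have
  opposite directions and norm at least $1$. Hence $2\leq N\sqrt{D'^2-1}$,
  which is item 1.

  For item 2, let $r>0$ and $e=\Phi(2r)-2\Phi(r)$. The function
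  \[
    h(y)=\norm{\Phi(y)}^2+\norm{\Phi(y)-\Phi(2r)}^2
    -2\norm{\Phi(y)-\Phi(r)}^2
  \]
  equals $-2\inner{\Phi(y)}e$ plus a constant. The same expression with the
  identity in place of $\Phi$ equals $2r^2$. Comparing the two term by
  term,
  \[
    |h(y)-2r^2|\leq(\lambda^2-1)\big(2r^2+4\norm{y-r}^2\big).
  \]
  If $e\neq0$, use this at $y=r$ and at
  $y=\Phi^{-1}(\Phi(r)+re/\norm e)$, for which $\norm{y-r}\leq\lambda r$.
  We get $2r\norm e\leq4(\lambda^4-1)r^2$. So the vectors
  $v_k=2^k\Phi(2^{-k})$ satisfy $\norm{v_k-v_{k+1}}\leq\lambda^4-1$, while
  $\norm{v_0-v_N}=2$.
\end{proof}

As $\ell(1+\varepsilon)\geq\log(4/\varepsilon)$, item 2 of
Theorem~\ref{th:main} and item 1 of Proposition~\ref{pr:lower} give the
solution of the problem stated in the Introduction.

\begin{corollary}\label{cr:main}
  For $0<\varepsilon\leq1$,
  \[
    1+\frac4{\lceil\log_2(3/\varepsilon)\rceil^2}
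    \leq D^*(\varepsilon)^2
    \leq\cosh\left(\frac{\pi^2}{\log(4/\varepsilon)}\right).
  \]
  In particular, $D^*(\varepsilon)=1+\Theta(1/\log^2(1/\varepsilon))$ as
  $\varepsilon\to0$.
\end{corollary}

The number of coordinates used in Corollary~\ref{cr:main} depends on
$\varepsilon$ as well as on $n$ and $m$. Restricting the homeomorphism of
Theorem~\ref{th:main} to $H$ gives a bound with no more coordinates than in
Theorem~\ref{th:3D}.

\begin{corollary}\label{cr:nm}
  There are absolute constants $\varepsilon_0>0$ and $C$ with the following
  property. If $0<\varepsilon\leq\varepsilon_0$, $A\subset\R^n$ and
  $f:A\to\R^m$ has distortion at most $1+\varepsilon$, then $f$ has an
  outer extension $F:\R^n\to\R^{m+n}$ of distortion at most
  $1+C/\log(1/\varepsilon)$.
\end{corollary}

We do not know whether the rate of Corollary~\ref{cr:main} can be attained
with only $m+n$ coordinates.

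\end{document}
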